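# Induced Ramsey numbers of bounded-degree graphs: an exponent independent of the degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is an absolute constant $C$ such that every $n$-vertex graph $H$ of maximum degree at most $\Delta$ satisfies $r_{\rm ind}(H)\le c(\Delta)n^C$. This solves a problem of Conlon, Fox and Sudakov. The best previous bound, due to Conlon, Fox and Zhao, was $c(\Delta)n^{2\Delta+8}$.

## 1. Introduction

The induced Ramsey number $r_{\rm ind}(H)$ is the least order of a graph $G$ such that every red/blue colouring of $E(G)$ contains a monochromatic copy of $H$ that is induced in $G$.

Trotter conjectured that $r_{\rm ind}(H)\le n^{d(\Delta)}$ for every $n$-vertex graph $H$ of maximum degree $\Delta$. Łuczak and Rödl [11] proved this with $d(\Delta)$ of tower type. Fox and Sudakov [7] obtained $d(\Delta)=O(\Delta\log\Delta)$. Conlon, Fox and Zhao [5] then proved
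$$r_{\rm ind}(H)\le c(\Delta)\,n^{2\Delta+8},$$
which to our knowledge is still the best bound. Linear bounds are known when the treewidth is also bounded [9]. The recent advances for general graphs [1, 2, 12, 13, 14] give bounds exponential in $n$ in the diagonal case.

The host graphs of [5, 7] contain every $n$-vertex graph of maximum degree $\Delta$ as an induced subgraph. Any such host has $\Omega_\Delta(n^{\Delta/2})$ vertices [3]. Conlon, Fox and Sudakov asked whether the dependence of the exponent on $\Delta$ can nevertheless be removed.

> **Problem** [4, Problem 3.6]. Does there exist a constant $d$ such that $r_{\rm ind}(H)\le c(\Delta)n^d$ for all graphs with $n$ vertices and maximum degree $\Delta$?

We show that the answer is yes.

**Theorem 1.** *For every $\Delta$ there is a constant $c(\Delta)$ such that every graph $H$ with $n$ vertices and maximum degree at most $\Delta$ satisfies*
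$$r_{\rm ind}(H)\le c(\Delta)\,n^{14400}.$$

We have not optimised the exponent. Like the problem, the theorem concerns two colours.

### Method

We start from the idea of Andrades, Campos, Filipe and Kats [1], which builds on Kohayakawa, Prömel and Rödl [10]. The host is tailored to $H$ by planting blow-ups of $H$ on flats of a finite vector space. If these contain no copy in one colour, then the other colour is dense in every large set. Raising the dimension supplies the randomness needed to turn this density into an induced copy.

In [1] the last step uses containers, and the dimension grows with the graph to be embedded. We need an absolute dimension, and we use a second-moment argument instead. There are three further ingredients.

1. Each vertex $u$ of the red copy may choose among many algebraic relations for the edges to its later neighbours. If there is no blue copy, then in each large set some choice is dense in red (Lemma 8).
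2. The edges arriving at $u$ must not reveal this choice. We hide it by twisting a bilinear form with the Frobenius maps of a tower of fields (Lemma 4). The height of the tower depends on $\Delta$, but the dimension does not. The idea that non-commuting maps can encode an order in bounded dimension also underlies the work of Freitag and Mutchnik [8].
3. The choices for different vertices are made compatible by following a single reference point, as in the argument of Erdős and Rado [6] (Section 6).

## 2. The host graph

### Constants

We may assume that $H$ has an edge. After adding isolated vertices, we may also assume that $n$ is sufficiently large in terms of $\Delta$. Asymptotic notation refers to $n\to\infty$ with $\Delta$ fixed.

Put $k=\Delta^2+1$ and $L=k^2$. Fix $\chi:V(H)\to[k]$ giving different values to any two vertices at distance $1$ or $2$. Write $u\to v$ if $uv\in E(H)$ and $\chi(u)<\chi(v)$. Split $[L]$ into the blocks $J_i=\{(i-1)k+1,\dots,ik\}$, $i\in[k]$.

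Define
$$\delta(c)=\frac{(c/2)^{2\Delta+1}}{2\Delta},\qquad \rho=\frac{\delta(1)}{2\Delta},$$
$$c_0=1,\qquad c_i=\min\Big\{\frac{c_{i-1}}6,\ \frac\rho2,\ \frac12\Big(\frac{c_{i-1}^2}3\Big)^{2\Delta}\Big\}\quad(i\in[k]).$$
Let $\delta=\delta(c_k)$ and $\varepsilon_*=(\delta^4/2)^4$. Fix a power of two $q\ge100/\delta^4$. In particular $q\ge1/c_k$ and $q\ge100/\delta(1)$.

Take fields $F_0\supset F_1\supset\dots\supset F_L=F$ with $|F_j|=q^{2^{L-j}}$. Let $\mathbb K\supset F_0$ be a field of order $Q$, where
$$n^{12}\le Q\le|F_0|\,n^{12}.$$
All these fields have characteristic two. The automorphism $\sigma_j(z)=z^{|F_j|}$ of $\mathbb K$ has fixed field $F_j$. We apply it to vectors coordinatewise.

### Encoding $H$

Given elements $a_v,b_v,b'_v,e_v\in\mathbb K$ for $v\in V(H)$, let $A_u$ be the $F$-span of $\{a_v:v\in N_H(u)\}$. Thus $|A_u|\le q^\Delta$. A **$u$-coset** is a set
$$e_u+b_v+b'_w+A_u,\qquad\text{where }v\to w.$$
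Here $vw$ is any edge of $H$, not necessarily incident with $u$. Let $S$ be the union of all $u$-cosets, over all $u$. Then $|S|=O(n^2)$.

**Lemma 2.** *The elements can be chosen so that, for all distinct non-adjacent $v,w\in V(H)$:*

*(i) $s+\lambda a_w\notin S$ whenever $s$ lies in a $v$-coset and $\lambda\in F\setminus\{0\}$;*

*(ii) $e_u+b_v+b'_w+\alpha\notin S$ whenever $u\in V(H)$ and $\alpha\in A_u$.*

*Proof.* Choose the $4n$ elements independently and uniformly. A violation is one of $O(n^5)$ linear equations in these elements, with coefficients in $F$.

None of these equations is an identity. In (i), the coefficients of the $e$-variables would force the element of $S$ to come from a $v$-coset, and then $a_w$ has coefficient $\lambda\ne0$. In (ii), the coefficients of the $b$- and $b'$-variables would force $v\to w$. So a violation has probability $O(n^5/Q)<1$. ∎

Fix such a choice. Put $D=300$ and $P=(\mathbb K^D)^4$. For $x=(y,\xi,\bar y,\bar\xi)$ and $x'=(y',\xi',\bar y',\bar\xi')$ in $P$, and for $j\in[L]$, define
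$$B_j(x,x')=\sigma_j(\xi\cdot y')+\bar\xi\cdot\bar y'.$$

**The host graph $G$** has vertex set $P$. Distinct $x,x'$ are adjacent if $B_j(x,x')\in S$ or $B_j(x',x)\in S$ for some $j\in[L]$. Its order is $Q^{1200}=O(n^{14400})$.

From now on, fix a red/blue colouring of $E(G)$. We must find a monochromatic induced copy of $H$.

### Pseudorandomness

For a real function $g$ on a product of two finite probability spaces, put
$$\|g\|_\square=\max_{\eta,\eta'}\big|\mathbb E\,g(x,z)\eta(x)\eta'(z)\big|,$$
where $\eta,\eta'$ take values in $[-1,1]$. We write $\|g\|_{X,Y}$ when the two measures are uniform on $X,Y\subseteq P$. The *density* of $X$ is $|X|/|P|$, and $X$ is **large** if its density is at least $n^{-3}$.

Let $R$ be the set of ordered pairs that form red edges. For $j\in[L]$ and $s\in\mathbb K$, put
$$\nu_{j,s}=Q\cdot\mathbf 1[B_j=s],\qquad f_{j,s}=\nu_{j,s}\mathbf 1_R,\qquad d_{j,s}(X,Y)=\mathbb E_{x\in X,\,z\in Y}f_{j,s}(x,z).$$

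Let $\psi:\mathbb K\to\{\pm1\}$ be a non-trivial additive character. For $t\ne0$, the matrix $(\psi(t\,\xi\cdot y))_{\xi,y\in\mathbb K^D}$ has orthogonal rows, so
$$\|\psi(t\,\xi\cdot y)\|_\square\le Q^{-D/2}=Q^{-150}.\tag{1}$$
We have $\nu_{j,s}-1=\sum_{t\ne0}\psi(t(B_j+s))$. Fixing all coordinates except $\bar\xi$ and $\bar y'$ and applying (1) gives $\|\nu_{j,s}-1\|_{P,P}\le Q^{-149}$. Hence
$$\|\nu_{j,s}-1\|_{X,Y}\le Q^{-148}\qquad\text{for all large }X,Y.\tag{2}$$

We often use (2) in the following form.

**Removal rule.** Consider an average of $\nu_{j,s}(x,z)\eta\eta'$ over independent variables, with $x$ and $z$ uniform in large sets. Suppose that $\eta$ does not depend on $z$, that $\eta'$ does not depend on $x$, and that $\|\eta\|_\infty\|\eta'\|_\infty\le Q^3$. Then deleting the factor $\nu_{j,s}(x,z)$ changes the average by at most $Q^{-145}$.

## 3. Random blow-ups

A **chart** is a pair $(\Phi,\bar\Phi)$ of surjective linear maps $\mathbb K^D\to\mathbb K^{16}\times\mathbb K\times\mathbb K$. In a random chart, the two maps are independent and uniform.

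A **label** is a triple $\ell=(j,h,r)\in[L]\times\mathbb K\times\mathbb K$. Let $\Omega_j$ be the set of $\zeta\in F_{j-1}^{16}$ for which $\zeta$ and $\sigma_j\zeta$ are linearly independent. Linear independence is always over $\mathbb K$.

Given a chart and a label $\ell=(j,h,r)$, generate a random vertex $x=(y,\xi,\bar y,\bar\xi)$ as follows. Choose $\zeta\in\Omega_j$ and $\gamma\in\mathbb K^{16}$, and then take
$$y\in\Phi^{-1}(\zeta,0,0),\qquad \xi=\Phi^{T}(\gamma,0,0),$$
$$\bar y\in\bar\Phi^{-1}(\zeta,h,1),\qquad \bar\xi=\bar\Phi^{T}(\sigma_j\gamma,1,r).$$
Each choice is made uniformly and independently. Write $\mu_\ell$ for the law of $x$ given the chart.

Suppose that $x'$ is generated in the same chart, from the label $(j',h',r')$ and the vector $\zeta'$. Then
$$\xi\cdot y'=\gamma\cdot\zeta',\qquad\bar\xi\cdot\bar y'=\sigma_j\gamma\cdot\zeta'+r+h'.\tag{3}$$
These formulas also hold for $x'=x$. If $j<j'$, then $\sigma_j\zeta'=\zeta'$, so
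$$B_j(x,x')=r+h'.\tag{4}$$

We shall show that, in a random chart, four such vertices look like a uniformly random 4-cycle of the relation (4).

For $\mathbf x\in P^t$, let $\operatorname{Gram}(\mathbf x)$ be the list of the $2t^2$ products $\xi_i\cdot y_l$ and $\bar\xi_i\cdot\bar y_l$, for $i,l\in[t]$. Fix $t$ labels and corresponding vectors $\zeta_1,\dots,\zeta_t$, and generate $t$ vertices independently in one chart. By (3), their Gram list is a function $\Gamma(\boldsymbol\gamma)$ of $\boldsymbol\gamma=(\gamma_1,\dots,\gamma_t)$ alone. For $\varphi:P^t\to[-1,1]$, define
$$\omega_{\boldsymbol\gamma}(\mathbf x)=Q^{2t^2}\,\mathbf 1[\operatorname{Gram}(\mathbf x)=\Gamma(\boldsymbol\gamma)],\qquad M=\mathbb E_{\boldsymbol\gamma}\,\mathbb E_{\mathbf x\in P^t}\,\varphi(\mathbf x)\,\omega_{\boldsymbol\gamma}(\mathbf x).$$
Let $\Theta$ be the expectation of $\varphi$ at the generated vertices, given the chart.

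**Lemma 3.** *If $t\le4$, then a random chart satisfies $|\Theta-M|\le Q^{-2}$ with probability $1-O(Q^{-5})$.*

*Proof.* We first show that
$$\mathbb E\,\Theta=M+O(Q^{-9})\qquad\text{for all }t\le8.\tag{5}$$

Fix vectors $p_1,\dots,p_t\in\mathbb K^{18}$ and linearly independent vectors $m_1,\dots,m_t\in\mathbb K^{18}$. Choose a random surjection $\Phi$, take $y_i$ uniformly in $\Phi^{-1}(p_i)$, and put $\xi_i=\Phi^Tm_i$. Let $\pi$ be the density of $(y_i,\xi_i)_{i\le t}$ with respect to the uniform measure. We compare it with
$$\omega=Q^{t^2}\,\mathbf 1[\xi_i\cdot y_l=m_i\cdot p_l\text{ for all }i,l].$$
Note that $\pi$ vanishes wherever $\omega$ does.

Let $I$ be the set on which the $y_i$ are linearly independent. At a point of $I$ with $\omega\ne0$, a uniformly random linear map satisfies all the equations $\Phi y_i=p_i$ and $\Phi^Tm_i=\xi_i$ with probability $Q^{-18t-t(D-t)}$. Each fibre of a surjection has size $Q^{D-18}$, and a random map is surjective with probability $1-O(Q^{17-D})$. Hence $\pi\le(1+O(Q^{17-D}))\omega$ on $I$.

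The mass of $\omega$ is at most $1$ on $I$, and is $O(Q^{71-D})$ outside $I$. The mass of $\pi$ outside $I$ is $O(Q^{25-D})$. It follows that $\|\pi-\omega\|_1=O(Q^{-200})$.

For fixed $\boldsymbol\gamma$, apply this to $\Phi$ and to $\bar\Phi$, which are independent. The required independence of the $m_i$ fails for an $O(Q^{-9})$ fraction of the $\boldsymbol\gamma$. The bounds on the mass of $\omega$ hold in that case too, so such $\boldsymbol\gamma$ contribute $O(Q^{-9})$ to both $\mathbb E\Theta$ and $M$. This proves (5).

Now let $t\le4$. Applying (5) to $2t$ vertices gives
$$\mathbb E\,\Theta^2=\mathbb E\big[\varphi(\mathbf x)\omega_{\boldsymbol\gamma}(\mathbf x)\,\varphi(\mathbf x')\omega_{\boldsymbol\gamma'}(\mathbf x')\,W\big]+O(Q^{-9}),$$
where all variables on the right are uniform. Here $W$ is a product of $4t^2\le64$ factors of the form $Q\cdot\mathbf 1[\xi\cdot y=\text{const}]$. Each factor pairs a vector from $\mathbf x$ with a vector from $\mathbf x'$, and different factors use different pairs.

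Expand these factors in characters. The trivial term contributes $M^2$. Each of the fewer than $Q^{64}$ other terms contains a non-trivial character of some product $\xi\cdot y$. Fix every variable except these two vectors. The remaining factors then split into a function of $\xi$ and a function of $y$, whose sup norms have product at most $Q^{64}$. By (1), the term has absolute value at most $Q^{64-150}$.

Thus $\mathbb E\Theta^2=M^2+O(Q^{-9})$. Together with (5), this gives $\mathbb E(\Theta-M)^2=O(Q^{-9})$. Markov's inequality completes the proof. ∎

Write $\mu_\ell^Z$ for $\mu_\ell$ conditioned on the set $Z$.

**Lemma 4 (sampling).** *Let $\ell=(j,h,r)$ be a label and $Z$ a large set. For a random chart, each of the following holds with probability $1-O(Q^{-5})$.*

*(a) $\mu_\ell(Z)\ge n^{-3}/2$.*

*(b) Given also a label $\ell'=(j',h',r')$ with $j<j'$, a large set $Z'$ and a function $\varphi:P^4\to[-1,1]$,*
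$$\bigg|\mathop{\mathbb E}_{\substack{x_1,x_2\sim\mu_\ell^Z\\x_3,x_4\sim\mu_{\ell'}^{Z'}}}\varphi\ -\mathop{\mathbb E}_{\substack{x_1,x_2\in Z\\x_3,x_4\in Z'}}\varphi\prod_{\substack{i=1,2\\l=3,4}}\nu_{j,r+h'}(x_i,x_l)\bigg|\le\frac{25}q.$$

*Proof.* Fix $\zeta\in\Omega_j$ and take $t=1$. Since $\zeta$ and $\sigma_j\zeta$ are independent, (3) shows that $\Gamma(\gamma)$ is uniform in $\mathbb K^2$. By Lemma 3, and because $|\Omega_j|=O(1)$, with the required probability we have
$$\mu_\ell(Z\mid\zeta)=(1+o(1))\,|Z|/|P|\qquad\text{for every }\zeta\in\Omega_j.\tag{6}$$
This proves (a). For (b), we may assume that (6) also holds for $\ell'$ and $Z'$.

Call $(\zeta_1,\dots,\zeta_4)\in(F_{j-1}^{16})^2\times(F_{j'-1}^{16})^2$ *generic* if

- the six vectors $\zeta_1,\dots,\zeta_4,\sigma_j\zeta_1,\sigma_j\zeta_2$ are independent, and
- the eight vectors $\zeta_1,\dots,\zeta_4,\sigma_{j'}\zeta_1,\dots,\sigma_{j'}\zeta_4$ are independent.

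We claim that at most a $12/q$ fraction of the tuples are not generic. Let $V\le\mathbb K^{16}$ have dimension at most $6$. Let $\zeta$ be uniform in $E^{16}$, where $E$ is a subfield containing $F_{l-1}$. Choose two standard basis vectors that are independent modulo $V$, and two linear functionals dual to them that vanish on $V$. Fix all coordinates of $\zeta$ except the two corresponding ones, $z_1$ and $z_2$.

The determinant of the two functionals evaluated at $\zeta$ and $\sigma_l\zeta$ is a polynomial in $z_1,z_2$ with leading part $z_1z_2^{|F_l|}+z_2z_1^{|F_l|}\neq0$. By the Schwartz–Zippel lemma, $\zeta$ and $\sigma_l\zeta$ are dependent modulo $V$ with probability at most $(|F_l|+1)/|E|\le2/q$. Apply this four times with $l=j'$. Then apply it twice with $l=j$, starting from the span of $\zeta_3,\zeta_4$. This proves the claim.

Generic tuples lie in $\Omega_j^2\times\Omega_{j'}^2$, so they form at least a $1-12/q$ fraction of that set. By (6), after conditioning on $Z$ and $Z'$ the tuple is generic with probability at least $1-12/q-o(1)$.

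Fix a generic tuple, and consider the eight Gram entries involving $\xi_i$ or $\bar\xi_i$. They depend only on $\gamma_i$. For $i=1,2$, (3) gives
$$\sigma_j(\xi_i\cdot y_l)=\sigma_j\gamma_i\cdot\sigma_j\zeta_l,\qquad\bar\xi_i\cdot\bar y_l=\sigma_j\gamma_i\cdot\zeta_l+\text{const}.$$
The map $\sigma_j$ fixes $\zeta_3$ and $\zeta_4$. By the first independence condition, these eight entries are therefore uniform subject only to
$$B_j(x_i,x_3)=B_j(x_i,x_4)=r+h'.$$
For $i=3,4$, the second independence condition shows that the eight entries are uniform with no constraint. Hence
$$\mathbb E_{\boldsymbol\gamma}\,\omega_{\boldsymbol\gamma}(\mathbf x)=\prod_{i=1,2}\ \prod_{l=3,4}\nu_{j,r+h'}(x_i,x_l).$$

Apply Lemma 3 to $\varphi\cdot\mathbf 1_{Z^2\times Z'^2}$, for each of the $O(1)$ generic tuples, and divide by the probabilities in (6). We have $Q^{-2}n^{12}=o(1)$. So, conditional on any generic tuple, the first expectation in (b) equals the second up to $o(1)$.

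By the removal rule, the second expectation has absolute value at most $1+o(1)$. The non-generic tuples therefore cause an error of at most $24/q+o(1)$. ∎

## 4. Two regularity lemmas

Say that $f=f_{j,s}$ is **$(\varepsilon,c)$-regular** on $(X,Y)$ if $\|f-\theta\|_{X,Y}\le\varepsilon$ for some constant $\theta\in[c,1]$. Replacing one of $X,Y$ by a subset of relative size at least $\kappa$ multiplies this norm by at most $1/\kappa$.

The next two lemmas are versions of standard facts about sparse regularity; compare [5]. We include their proofs.

**Lemma 5.** *For each $\varepsilon\in(0,1)$ there is $\kappa=\kappa(\varepsilon,\Delta)\in(0,1)$ such that the following holds for large $n$. Let $j\in[L]$, let $T\subseteq\mathbb K$ satisfy $1\le|T|\le q^\Delta$, and let $X,Y$ have density at least $n^{-3}/\kappa$. Then there are $X'\subseteq X$ and $Y'\subseteq Y$ of relative size at least $\kappa$, and numbers $\theta_s\in[0,1]$, such that*
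$$\|f_{j,s}-\theta_s\|_{X',Y'}\le\varepsilon\quad(s\in T),\qquad \mathbb E_{s\in T}\,\theta_s\ge\mathbb E_{s\in T}\,d_{j,s}(X,Y)-\varepsilon.$$

*Proof.* Write $d_s=d_{j,s}$. On pairs of large sets, (2) gives $0\le d_s\le1+o(1)$. So the potential $\Psi=\mathbb E_{s\in T}(d_s+\varepsilon d_s^2/4)$ lies in $[0,2]$.

Suppose that on the current pair $\|f_{j,s}-d_s\|_\square>\varepsilon/2$ for some $s$. This is witnessed by two $\pm1$-valued test functions. Put $\tau=\varepsilon/100$. If a test function takes one of its values on less than a $\tau$ fraction of its domain, replace it by its other value. By (2), each replacement changes the correlation by at most $5\tau$, so the correlation still exceeds $\varepsilon/4$.

The test functions now split the pair into at most four rectangles, whose sides have relative size at least $\tau$. The weighted variance of $d_s$ over these rectangles exceeds $\varepsilon^2/16$. By convexity, on some rectangle $\Psi$ has increased by at least $\varepsilon^3/(64q^\Delta)$. Pass to that rectangle and repeat.

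Put $N=\lceil128q^\Delta/\varepsilon^3\rceil$ and $\kappa=\tau^{N+1}$. The sets stay large for $N+1$ steps, so the process stops within $N$ steps. Since $\Psi$ never decreases, $\mathbb E_sd_s$ has fallen by at most $\varepsilon/4+o(1)$. Take $\theta_s=\min(d_s,1)$ on the final pair. ∎

**Lemma 6.** *Let $X,Y$ be large, and suppose that $\|f_{j,s}-\theta\|_{X,Y}\le\varepsilon\le 1$ with $\theta\in[0,1]$. Then $g=\nu_{j,s}(\mathbf 1_R-\theta)$ satisfies*
$$\mathop{\mathbb E}_{x,x'\in X,\ z,z'\in Y}g(x,z)g(x',z)g(x,z')g(x',z')\le\varepsilon^{1/4}+o(1).$$

*Proof.* Write $\nu=\nu_{j,s}$. We have $|g|\le\nu\le Q$ and $\|g\|_\square\le\varepsilon+o(1)$. Put
$$\Lambda(x,x')=\mathbb E_z\,g(x,z)g(x',z),\quad N(x,x')=\mathbb E_z\,\nu(x,z)\nu(x',z),\quad m(z)=\mathbb E_x\,\nu(x,z).$$
Applying the removal rule to $\mathbb E(N-1)^2$ and $\mathbb E(m-1)^2$ shows that $\mathbb E|N-1|$ and $\mathbb E|m-1|$ are at most $Q^{-70}$.

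Let $\tilde\Lambda$ be $\Lambda$ truncated to $[-1,1]$. Since $|\Lambda|\le N$, we have $|\Lambda-\tilde\Lambda|\le|N-1|$. The quantity to be bounded is therefore
$$\mathbb E\,\Lambda^2=\mathbb E_z\,\mathbb E_{x,x'}\,\tilde\Lambda(x,x')g(x,z)g(x',z)+o(1).\tag{7}$$

For test functions $\eta,\eta'$, we have
$$\mathbb E\,\Lambda(x,x')\eta(x)\eta'(x')=\mathbb E\,g(x,z)\eta(x)\eta''(z),\qquad\text{where }\eta''(z)=\mathbb E_{x'}\,g(x',z)\eta'(x').$$
Since $|\eta''|\le m$, truncating $\eta''$ to $[-1,1]$ changes this by $o(1)$. Hence $\|\tilde\Lambda\|_\square\le\varepsilon+o(1)$.

Fix $z$, and weight the uniform measure on $X$ by $\nu(\cdot,z)$. This measure has total mass $m(z)$, and $\tilde\Lambda$ defines a symmetric operator on its $L^2$-space. The trace of the fourth power of this operator is
$$C(z)=\mathbb E_{x_1,\dots,x_4}\prod_{i\in\mathbb Z/4}\nu(x_i,z)\tilde\Lambda(x_i,x_{i+1}),$$
so its norm is at most $C(z)^{1/4}$. Since $|g|\le\nu$, the inner expectation in (7) is at most $m(z)C(z)^{1/4}$.

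By the removal rule,
$$\mathbb E\,C=\mathbb E\prod_i\tilde\Lambda(x_i,x_{i+1})+o(1)\le\|\tilde\Lambda\|_\square+o(1)\le\varepsilon+o(1).$$
Thus $\mathbb E\Lambda^2\le(\mathbb Em^2)^{1/2}(\mathbb EC)^{1/4}+o(1)\le\varepsilon^{1/4}+o(1)$. ∎

## 5. Finding induced copies

A **placement** assigns to each $v\in V(H)$ a label $(j_v,h_v,r_v)$ and a large set $Z_v$, such that

- $j_u<j_v$ and $r_u+h_v\in S$ whenever $u\to v$;
- $r_v+h_w\notin S$ whenever $v,w$ are distinct and non-adjacent.

The sets $Z_v$ may overlap. For $u\to v$, write $f_{uv}=f_{j_u,r_u+h_v}$.

**Proposition 7.** *Consider a placement.*

*(a) If, for every $u\to v$, the mean of $f_{uv}$ on $Z_u\times Z_v$ is at most $\delta(1)/2$, then $G$ has a blue induced copy of $H$.*

*(b) If, for every $u\to v$, the function $f_{uv}$ is $(\varepsilon_*,c_k)$-regular on $(Z_u,Z_v)$, then $G$ has a red induced copy of $H$.*

*Proof.* We use Lemma 4(a) for each vertex, and Lemma 4(b) for each edge with a function $\varphi$ specified below. By a union bound, some chart satisfies all these $O(n)$ conclusions. Fix it. Let $\mu_v$ be the law given by the label of $v$, conditioned on $Z_v$.

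*Non-edges.* Let $v,w$ be distinct and non-adjacent, and generate $x,x'$ independently from their labels. By (3), for each $i\in[L]$,
$$B_i(x,x')=\sigma_i\gamma\cdot\sigma_i\zeta'+\sigma_{j_v}\gamma\cdot\zeta'+r_v+h_w.$$
For fixed $\zeta'$, this is a polynomial in $\gamma$ of degree at most $|F_0|$, and its constant term is not in $S$. If the polynomial is constant, its value is never in $S$. Otherwise, by the Schwartz–Zippel lemma, its value is in $S$ with probability at most $|F_0||S|/Q$. The same holds for $B_i(x',x)$.

For any two labels, $x=x'$ forces $\gamma=\gamma'$, which has probability $Q^{-16}$. Conditioning on $Z_v\times Z_w$ multiplies probabilities by at most $4n^6$. Hence
$$(\mu_v\times\mu_w)\{(x,x'):x=x'\text{ or }xx'\in E(G)\}=O(n^8/Q)\le n^{-3}.\tag{8}$$

*Edges in case (a).* Let $u\to v$ and take $\varphi=\mathbf 1_R(x_1,x_3)$. By Lemma 4 and the removal rule, a pair drawn from $\mu_u\times\mu_v$ is red with probability at most $\delta(1)/2+25/q+o(1)$. By (4), the pair is an edge unless its ends coincide, which has probability $o(1)$. So it is blue with probability at least $1-\delta(1)$.

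*Edges in case (b).* Let $\theta\in[c_k,1]$ witness the regularity of $f_{uv}$, and take
$$\varphi=\prod_{i=1,2}\ \prod_{l=3,4}\big(\mathbf 1_R(x_i,x_l)-\theta\big).$$
Two applications of Cauchy–Schwarz, followed by Lemmas 4 and 6, show that with respect to $\mu_u\times\mu_v$,
$$\|\mathbf 1_R-\theta\|_\square^4\le\mathbb E\varphi\le\varepsilon_*^{1/4}+25/q+o(1)\le\delta^4.$$

*Embedding.* Let $\mathcal C$ be the blue graph and $c=1$ in case (a). Let $\mathcal C$ be the red graph and $c=c_k$ in case (b). In both cases, for each edge $uv$ there is $\theta\ge c$ with
$$\|\mathbf 1_{\mathcal C}-\theta\|_\square\le\delta(c)\qquad\text{with respect to }\mu_u\times\mu_v.\tag{9}$$

Say that two vertices of $G$ *conflict* if they are equal or adjacent. Embed the vertices of $H$ one at a time. For an unembedded $w$, let $C_w$ be the common $\mathcal C$-neighbourhood of the images of its embedded neighbours. We maintain $\mu_w(C_w)\ge(c/2)^m$, where $m$ is the number of these neighbours.

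When embedding $v$, exclude the following vertices.

1. Those that conflict with a set of $\mu_w$-measure more than $n^{-3/2}$, for some non-neighbour $w\neq v$. By (8), these have $\mu_v$-measure at most $n^{-1/2}$.
2. Those that conflict with the image of an embedded non-neighbour of $v$. By the first exclusion at earlier steps, these have measure at most $n^{-1/2}$.
3. Those whose $\mathcal C$-neighbourhood in $C_w$ has measure less than $(c/2)\mu_w(C_w)$, for some unembedded neighbour $w$. By (9), these have measure at most $\Delta\delta(c)(2/c)^{\Delta+1}=\frac12(c/2)^\Delta$.

Since $\mu_v(C_v)\ge(c/2)^\Delta$, some vertex of $C_v$ remains, and we map $v$ to it. The process gives an induced copy of $H$ with all its edges in $\mathcal C$. ∎

For the rest of the proof, **assume that $G$ has no blue induced copy of $H$**. The next lemma is our counterpart of the local density lemma of [1].

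**Lemma 8.** *For every large set $Y$ and every $u\in V(H)$, there are $j\in J_{\chi(u)}$ and a $u$-coset $T$ such that $\mathbb E_{s\in T}\,d_{j,s}(Y,Y)\ge\rho$.*

*Proof.* Suppose that this fails for $Y$ and $u$. For every $v\in V(H)$, put
$$Z_v=Y,\qquad j_v=(\chi(u)-1)k+\chi(v),\qquad h_v=b'_v,\qquad r_v=e_u+b_v+\alpha_v,$$
where $\alpha_v\in A_u$ is to be chosen. By Lemma 2(ii), this is a placement for any choice of the $\alpha_v$.

If $\alpha_v$ is uniform and $v\to w$, then $r_v+h_w$ is uniform in a $u$-coset. Also $j_v\in J_{\chi(u)}$. So, separately for each $v$, we can choose $\alpha_v$ with
$$\sum_{w:\,v\to w}d_{j_v,r_v+h_w}(Y,Y)\le\Delta\rho=\delta(1)/2.$$
Proposition 7(a) now gives a blue induced copy of $H$, a contradiction. ∎

## 6. Constructing a red placement

A **state** of $u\in V(H)$ is a triple $(j_u,Z_u,T_u)$, where $j_u\in J_{\chi(u)}$, the set $Z_u\subseteq P$ is non-empty, and $T_u$ is a non-empty subset of a $u$-coset. The set $T_u$ holds the values still available for $r_u$.

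The state is **$c$-good for** a point $p\in P$ if
$$|T_u|\ge c|A_u|\qquad\text{and}\qquad\mathbb E_{r\in T_u}\,\mathbb E_{x\in Z_u}\,f_{j_u,r}(x,p)\ge c.$$
We call the last expectation the *degree* of the state at $p$.

**Lemma 9 (extension).** *For each $\varepsilon>0$ there is $\kappa=\kappa(\varepsilon,\Delta)\in(0,1)$ such that the following holds for large $n$. Let $v\in V(H)$ and $i=\chi(v)$. Suppose that each $u\to v$ has a state $(j_u,Z_u,T_u)$, with $Z_u$ of density at least $n^{-5/2}$. Let $U\subseteq P$ have density at least $n^{-2}$, and suppose that all these states are $c_{i-1}$-good for every point of $U$.*

*Then there are an element $h_v=\lambda a_v$ with $\lambda\in F\setminus\{0\}$, a state $(j_v,Z_v,T_v)$ of $v$, subsets $Z'_u\subseteq Z_u$ and $T'_u\subseteq T_u$ for $u\to v$, and a set $U'\subseteq U$, such that:*

*(i) $|Z_v|\ge\kappa|U|$, $|U'|\ge\kappa|U|$, and $|Z'_u|\ge\kappa|Z_u|$ for all $u\to v$;*

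*(ii) $f_{j_u,r+h_v}$ is $(\varepsilon,c_i)$-regular on $(Z'_u,Z_v)$ for all $u\to v$ and $r\in T'_u$;*

*(iii) the state of $v$ and all the states $(j_u,Z'_u,T'_u)$ are $c_i$-good for every point of $U'$.*

*Proof.* Write $c=c_{i-1}$. We may assume that $\varepsilon\le\rho c_k/(36\Delta)$.

*Step 1: regularise.* Start with $Y=U$. For each $u\to v$ in turn, apply Lemma 5 to $j_u$, $T_u$ and the pair $(Z_u,Y)$. This gives $Z'_u$ and a subset of $Y$, which replaces $Y$. Before each application the mean $\mathbb E_{r\in T_u}d_{j_u,r}(Z_u,Y)$ is at least $c$, because $Y\subseteq U$.

There are at most $\Delta$ applications. Choose their precisions in reverse order, taking each to be $\varepsilon$ times the product of the constants $\kappa$ of the later applications. At the end, all sets have shrunk by a bounded factor, and there are $\theta_{u,r}\in[0,1]$ with
$$\|f_{j_u,r}-\theta_{u,r}\|_{Z'_u,Y}\le\varepsilon\quad(r\in T_u),\qquad\mathbb E_{r\in T_u}\theta_{u,r}\ge2c/3.$$
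Put $T_u^*=\{r\in T_u:\theta_{u,r}\ge c/3\}$. Then $|T_u^*|\ge(c/3)|T_u|\ge(c^2/3)|A_u|$. Set $Z_v=Y$.

*Step 2: choose $h_v$.* We use the usual recurrence argument. If there is no $u\to v$, take $\lambda=1$. Otherwise, the product $\mathcal T=\prod_{u\to v}T_u^*$ has density at least $\tau=(c^2/3)^\Delta$ in a coset of $\prod_{u\to v}A_u$. Since $a_v\in A_u$ for every $u\to v$, the $q$ translates
$$\mathcal T+\lambda(a_v,\dots,a_v),\qquad\lambda\in F,$$
lie in the same coset.

By Cauchy–Schwarz, the mean density of the intersection of two translates is at least $\tau^2$. Pairs with the same $\lambda$ contribute at most $1/q\le c_i\le\tau^2/2$ to this mean. So for some $\lambda\ne0$, the set $\mathcal T$ meets its translate in density at least $\tau^2/2\ge c_i$.

Put $h_v=\lambda a_v$ and $T'_u=\{r\in T_u^*:r+h_v\in T_u^*\}$. The intersection just found is $\prod_uT'_u$, so $|T'_u|\ge c_i|A_u|$ for every $u\to v$. Property (ii) holds because $r+h_v\in T_u^*$ for all $r\in T'_u$.

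*Step 3: choose the state of $v$.* Apply Lemma 8 to $Y$ and $v$, obtaining $j_v$ and a $v$-coset $T_v$. Let $Y_1$ be the set of $p\in Y$ at which $(j_v,Y,T_v)$ has degree at least $\rho/2$. By (2),
$$\rho\le\rho/2+|Y_1|/|Y|+o(1),$$
so $|Y_1|\ge(\rho/3)|Y|$.

For $u\to v$, the function $\mathbb E_{r\in T'_u}f_{j_u,r}$ is within $\varepsilon$ of a constant at least $c/3$, in the norm $\|\cdot\|_{Z'_u,Y}$. So the new state of $u$ has degree below $c/6$ on at most a $6\varepsilon/c\le\rho/(6\Delta)$ fraction of $Y$. Remove these points from $Y_1$, for all $u\to v$, and call the remainder $U'$. Then $|U'|\ge(\rho/6)|Y|$, which gives (i) for a suitable $\kappa$, and (iii) holds. ∎

### Proof of Theorem 1

Put $\varepsilon_k=\varepsilon_*$. For $i=k,k-1,\dots,1$, let $\kappa_i$ be given by Lemma 9 with $\varepsilon=\varepsilon_i$, and put $\varepsilon_{i-1}=\kappa_i^2\varepsilon_i$. All these constants depend only on $\Delta$.

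**Lists of extensions.** An *input* for $v$ is a choice of states for all $u\to v$, in which every $Z_u$ has density at least $n^{-5/2}$. For each $v$ and each input we fix a list of extensions, as follows.

Let $i=\chi(v)$, and let $U$ be the set of points for which all states in the input are $c_{i-1}$-good. While $U$ has density at least $n^{-2}$, apply Lemma 9 with $\varepsilon_i$, record its output, and remove $U'$ from $U$. Each step removes at least a $\kappa_i$ fraction of $U$, so the list has length $O(\log n)$. Call the final set $U$ the *leftover* of the input. Its density is less than $n^{-2}$.

**The process.** Given a reference point $p\in P$, run rounds $i=1,\dots,k$. In round $i$, each $v$ with $\chi(v)=i$ takes as its input the current states of the vertices $u\to v$.

- If $p$ lies in the leftover of this input, the process fails.
- Otherwise, use the recorded output whose set $U'$ contains $p$. It defines $h_v$ and the state of $v$, and it updates the states of the vertices $u\to v$.

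Vertices with the same value of $\chi$ have disjoint neighbourhoods, so each state is updated at most once in a round. As long as the process has not failed, the following hold after round $i$.

1. Every $u$ with $\chi(u)\le i$ has a state that is $c_i$-good for $p$, and $Z_u$ has density at least $\kappa_1\cdots\kappa_i\,n^{-2}\ge n^{-5/2}$.
2. If $u\to v$, $\chi(v)\le i$ and $r\in T_u$, then $f_{j_u,r+h_v}$ is $(\varepsilon_i,c_i)$-regular on $(Z_u,Z_v)$.

Indeed, by the first property for round $i-1$, the inputs in round $i$ are valid, and $p$ lies in the leftover or in a recorded set $U'$. Lemma 9 then gives the first property, and also the second when $\chi(v)=i$. For an earlier edge $u\to v$, the set $T_u$ can only shrink, and each of $Z_u,Z_v$ keeps at least a $\kappa_i$ fraction. So the regularity parameter becomes at most $\varepsilon_{i-1}/\kappa_i^2=\varepsilon_i$.

**Some reference point succeeds.** Let $M_i\ge1$ bound the number of different states that any one vertex can have after round $i$, as $p$ ranges over the points for which the process has not failed. Take $M_0=1$.

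In round $i$, a vertex $v$ can receive at most $M_{i-1}^\Delta$ different inputs. The states it creates or updates are determined by its input and a position in the corresponding list. So we may take $M_i=O(M_{i-1}^\Delta\log n)$. Since $k$ is a constant, every $M_i$ is $(\log n)^{O(1)}$.

At most $n(\log n)^{O(1)}$ leftovers are therefore ever encountered. Their union has density at most $(\log n)^{O(1)}/n<1$. Choose $p$ outside this union. The process then completes all $k$ rounds.

**Conclusion.** Take the final states, choose any $r_v\in T_v$, and give $v$ the label $(j_v,h_v,r_v)$ and the large set $Z_v$.

If $u\to v$, then $j_u<j_v$, because $j_u\in J_{\chi(u)}$ and $j_v\in J_{\chi(v)}$. Also $r_u+h_v\in S$, because $r_u$ lies in a $u$-coset and $h_v\in A_u$. If $v,w$ are distinct and non-adjacent, then $r_v+h_w\notin S$ by Lemma 2(i). So we have a placement.

By the second property above, every $f_{uv}$ is $(\varepsilon_*,c_k)$-regular on $(Z_u,Z_v)$. Proposition 7(b) gives a red induced copy of $H$.

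Thus every red/blue colouring of $E(G)$ contains a monochromatic induced copy of $H$, and for all sufficiently large $n$,
$$r_{\rm ind}(H)\le Q^{1200}\le|F_0|^{1200}\,n^{14400}.$$
Since $|F_0|$ depends only on $\Delta$, the theorem follows. ∎

## References

1. B. Andrades, M. Campos, R. Filipe and A. Kats, *Off-diagonal induced Ramsey numbers*, arXiv:2611.06886.
2. L. Aragão, M. Campos, G. Dahia, R. Filipe and J. P. Marciano, *An exponential upper bound for induced Ramsey numbers*, preprint, 2025.
3. S. Butler, *Induced-universal graphs for graphs with bounded maximum degree*, Graphs Combin. 25 (2009).
4. D. Conlon, J. Fox and B. Sudakov, *Recent developments in graph Ramsey theory*, Surveys in Combinatorics 2015, 49–118; arXiv:1501.02474.
5. D. Conlon, J. Fox and Y. Zhao, *Extremal results in sparse pseudorandom graphs*, Adv. Math. 256 (2014).
6. P. Erdős and R. Rado, *Combinatorial theorems on classifications of subsets of a given set*, Proc. London Math. Soc. (3) 2 (1952).
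7. J. Fox and B. Sudakov, *Induced Ramsey-type theorems*, Adv. Math. 219 (2008).
8. J. Freitag and S. Mutchnik, *A counterexample to the stable forking conjecture*, arXiv:2609.00436.
9. Z. Hunter and B. Sudakov, *Induced Ramsey problems for trees and graphs with bounded treewidth*, arXiv:2406.00352.
10. Y. Kohayakawa, H. J. Prömel and V. Rödl, *Induced Ramsey numbers*, Combinatorica 18 (1998).
11. T. Łuczak and V. Rödl, *On induced Ramsey numbers for graphs with bounded maximum degree*, J. Combin. Theory Ser. B 66 (1996).
12. R. Nenadov, *Erdős–Szekeres bound for induced Ramsey numbers*, arXiv:2611.36811.
13. T. Yang, *Hypergraph containers with deferred constraints*, arXiv:2611.39808.
14. C. Zhong, M. Kashima and Y. Mao, *A solution to the Kohayakawa–Prömel–Rödl conjecture*, arXiv:2610.27478.
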